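\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[vlined,ruled,linesnumbered]{algorithm2e}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}

\title{Memoryless Policies for Submodular Markov Decision Processes\\ Are Optimal up to Polylogarithmic Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a Markov Decision Process (MDP) with additive rewards, an agent can act optimally by looking only at the current state and time. This fails when the reward is a monotone submodular function of the trajectory, since the worth of a visit then depends on the earlier visits. For such Submodular MDPs, the known guarantee for memoryless policies is linear in the horizon $H$, and all better general guarantees use policies that store parts of the trajectory.

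We prove that forgetting the entire past costs only a polylogarithmic factor. Every Submodular MDP of size $n$ has a deterministic memoryless policy that is an $O(\log^5 n\log^2 H)$-approximation to the best history-dependent policy, and such a policy can be found in randomized polynomial time. Previously, a polylogarithmic guarantee required quasi-polynomial time and a history-dependent policy of quasi-polynomial size.

We also show that memoryless policies can lose a factor $\Omega(\log n)$, and we determine how much memory helps. For $\lceil\log n\rceil^3\le b\le n$, the worst-case ratio of the best policy with $b$ bits of memory is $\Theta(\log n/\log b)$. In particular, a constant ratio requires $n^{\Omega(1)}$ bits, regardless of running time.
\end{abstract}

\section{Introduction}

In a Submodular Markov Decision Process, an agent moves through a finite state space for $H$ steps. In each step it picks an action, and the next state is drawn from a known distribution that depends on the current state and this action. The reward is the value of a non-negative monotone submodular function $f$ on the set of states and actions that occurred.\footnote{We access $f$ through a value oracle and write $f(X\mid Y)=f(X\cup Y)-f(Y)$. The function is monotone and submodular if $f(X\mid Y)\ge f(X\mid Y')\ge0$ whenever $Y\subseteq Y'$. We assume $f(\emptyset)=0$ without loss of generality. Logarithms written as $\log$ have base $2$.}
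We write $\opt$ for the largest expected reward of a policy that may use the whole history. We write $n$ for the size of the time-expanded process, which is of the order of $H$ times the number of state-action pairs. The model was introduced in~\cite{WZC20,PMZK24} to capture tasks such as coverage, monitoring, and experimental design.

A policy is \emph{Markovian}, or \emph{memoryless}, if its action depends only on the current state and time. Much of the theory and practice of MDPs rests on the fact that such policies are optimal for additive rewards. For submodular rewards they are not, because an agent without memory cannot tell whether it is about to collect something for the second time. Maximizing the sum of the singleton values gives a Markovian $O(H)$-approximation, and we know of no better general bound for this class. Rohwedder and Zenklusen~\cite{RZ26} obtained the first sublinear ratios by letting the agent remember selected vertices of its trajectory. With $O(1/\eps)$ remembered vertices they achieve $O(H^\eps)$ in time $n^{O(1/\eps)}$, and with $O(\log H)$ vertices they achieve $O(\log H)$ in time $n^{O(\log H)}$. They ask whether polynomial time suffices for the latter guarantee, and what the true trade-off between the size of a policy and its performance is.

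Our main result is that a polylogarithmic ratio needs no memory at all.

\begin{theorem}\label{thm:main}
Every Submodular MDP has a deterministic Markovian policy with expected reward at least $\opt/O(\log^5 n\log^2 H)$. A randomized polynomial time algorithm finds such a policy with high probability. If $f(\{v\})\le n^{O(1)}\opt$ for all $v$, the ratio improves to $O(\log^4 n\log^2H)$.
\end{theorem}

The policy is a table with one action for each state and time, just as in the additive case. The ratio does not depend on the curvature of $f$ or on the magnitudes of the rewards and transition probabilities.

For additive rewards, memory can be removed by a theorem of Derman and Strauch~\cite{DS66}: every policy has a Markovian counterpart that uses each action in each state and at each time with the same probability. This operation can destroy submodular value. Consider an agent that starts at a uniformly random point of a cycle of length $H$, flips one coin to choose a direction, and then walks around the cycle. It sees all $H$ points. Its Markovian counterpart is the simple random walk, which sees $O(\sqrt H)$ points in expectation. Here the remedy is to flip the coin in advance, that is, to use a \emph{mixture} of Markovian policies. Theorem~\ref{thm:main} implies that such a remedy always exists, and that it need not depend on $f$.

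\begin{corollary}\label{cor:universal}
For every policy $\sigma$ of an MDP there is a distribution $\K$ over deterministic Markovian policies such that $\E_{\K}[f]\ge \E_\sigma[f]/O(\log^5n\log^2H)$ holds for all non-negative monotone submodular functions $f$ simultaneously.
\end{corollary}

For instance, $\K$ visits every set of states with at least a $1/\mathrm{polylog}(n)$ fraction of the probability with which $\sigma$ visits it.

The cycle suggests that memory serves to keep moving in one direction where a forgetful agent would diffuse. Our proof follows this intuition in two steps. The first step does not involve submodularity. Suppose that the final states are points in Euclidean space. We show that a mixture of Markovian policies can get as far from any given point as a history-dependent policy can, up to a factor $O(\log^3n)$ in the expected squared distance. It does so without giving up any additive reward, which allows us to apply the statement many times without compounding the loss. The second step supplies the geometry. We represent a state by the square roots of the probabilities with which our own policy visits later states from there. If a trajectory is much more valuable than our policy, then it must move a lot in this representation. By the first step, our policy then moves a lot as well, and an entropy argument converts its movement into reward.

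\subsection{Memory versus approximation}

A \emph{$b$-bit policy} has a register of $b$ bits. In every step it may rewrite the register and choose its action by an arbitrary randomized rule that depends on the current state, the time, and the register. Markovian policies are the case $b=0$, and the $O(\log H)$-approximation of~\cite{RZ26} has $b=O(\log H\log n)$. The following lower bound is information-theoretic.

\begin{theorem}\label{thm:lower}
For all $n\ge2$ and $b\ge0$ there is a Submodular MDP of size at most $n$, whose reward counts distinct colors, on which every $b$-bit policy has approximation ratio $\Omega\bigl(\log n/\log(2+b\log n)\bigr)$.
\end{theorem}

Thus the loss in Theorem~\ref{thm:main} cannot be reduced below $\Omega(\log n)$. Even quasi-polynomially many memory states leave a loss of $\Omega(\log n/\log\log n)$. Above a polylogarithmic number of bits, the lower bound is tight.

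\begin{theorem}\label{thm:upper}
If $b\ge\lceil\log n\rceil^3$, then every Submodular MDP has a $b$-bit policy with approximation ratio at most $2+3\log H/\log b$. Hence, for $\lceil\log n\rceil^3\le b\le n$, the worst-case ratio of $b$-bit policies is $\Theta(\log n/\log b)$.
\end{theorem}

Theorem~\ref{thm:upper} is an existence statement. Its short proof combines the conditioning scheme of~\cite{RZ26} with the idea of Chekuri and P\'al~\cite{CP05} of fixing several split points at once.

\subsection{Other related works}

Prajapat et al.~\cite{PMZK24} show that Markovian policies are optimal for deterministic dynamics and achieve a $1-c$ fraction of the optimum for rewards of curvature $c$; see also~\cite{DPK24}. In many of their experiments, Markovian policies come close to history-dependent ones. Zolfimoselo, Geroliminis, and Kamgarpour~\cite{ZGK26} analyze policies that remember a window of recent states under a refined curvature assumption. These curvature bounds give nothing for general coverage functions. That memory can strictly help is known for several non-additive objectives~\cite{MDR22,PBC26}. Our question resembles that of adaptivity gaps in stochastic probing~\cite{GNS17}, where, however, the random outcomes do not move the agent.

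With deterministic dynamics the problem becomes Submodular Orienteering. Recursive Greedy~\cite{CP05} gives a logarithmic ratio for it in quasi-polynomial time, and Rohwedder~\cite{Roh26} recently obtained the ratio $2^{O(\sqrt{\log n\log\log n})}$ in polynomial time. Memory plays no role in that case, but the algorithmic part of Theorem~\ref{thm:main} still applies, after removing the length bound by the preprocessing in~\cite{Roh26}.

The effect of memory on the cycle is familiar from lifted Markov chains~\cite{CLP99,DHN00}. We take the dyadic organization of time from~\cite{CP05,RZ26} and use it as in the classical Rademacher--Menshov chaining argument. We also use region growing~\cite{LR99}, a good-$\lambda$ inequality in the style of Burkholder and Gundy~\cite{BG70}, random projections~\cite{JL84}, multiplicative weights~\cite{FS99}, maximal couplings of Markov chains~\cite{Gri75,Pit76}, and Doob's $h$-transform. The critical branching process behind Theorem~\ref{thm:lower} is inspired by the lower bounds for Group Steiner Tree~\cite{HKKSW07,HK03}.

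\section{Spreading Without Memory}\label{sec:spread}

We use the graph model of~\cite{RZ26}. A \emph{process} is a directed graph whose vertices are partitioned into layers, with all arcs going from one layer to the next. Every vertex $v$ outside the last layer has an outgoing arc. It is either a \emph{decision vertex}, where the policy chooses the successor, or a \emph{chance vertex}, where the successor is drawn from a given distribution $p_v$. An MDP in the usual form has a decision vertex for each time and state, and a chance vertex for each time, state, and action. A policy may be randomized and may depend on the trajectory so far. It is Markovian if it depends only on the current vertex. A \emph{mixture} is a distribution over Markovian policies, from which one policy is drawn in advance, independently of the start vertex.

We use four standard facts.
\begin{enumerate}[nosep,label=(\roman*)]
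\item For additive rewards, Bellman's recursion yields a deterministic Markovian policy that is optimal from every vertex.
\item For every policy and start distribution, some Markovian policy uses every arc with the same probability~\cite{DS66}. It picks each outgoing arc in proportion to that probability.
\item A Markovian policy is equivalent to a mixture of deterministic ones. No vertex is visited twice, so all its choices can be drawn in advance.
\item Conditioned on a prefix of the trajectory, or only on the last vertex of that prefix, the rest of the trajectory is again generated by a policy.
\end{enumerate}

Let $Z$ denote the last vertex of the trajectory, and let $\E_{\sigma,u}$ denote expectation under the policy or mixture $\sigma$ started at $u$. This section proves our main technical result.\footnote{We describe the algorithms in real arithmetic. Irrational numbers arise only in the quantities $\varphi,\psi,\ell,\xi$ below and in the multiplicative weights. They can be rounded to $O(\log n)$ bits, using rational points of the unit circle for $\xi$ and $\Theta$, since our estimates tolerate inverse polynomial additive errors.}

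\begin{lemma}\label{lem:spread}
Consider a process with at most $n$ vertices, in which each vertex $z$ of the last layer has a reward $c(z)\in\R$ and a position $\psi(z)\in\R^n$ with $|c(z)|,\|\psi(z)\|\le n^{O(1)}$. Let $\delta\ge n^{-O(1)}$. For some $\alpha=O(\log^3n)$, we can compute in expected polynomial time a mixture $\K$ such that
\[
\E_{\K,u}\bigl[c(Z)+\|\psi(Z)-x\|^2\bigr]\ \ge\ \E_{\sigma,u}\Bigl[c(Z)+\frac1\alpha\|\psi(Z)-x\|^2\Bigr]-\delta
\]
for every vertex $u$ of the first layer, every $x\in\R^n$, and every policy $\sigma$.
\end{lemma}

For one pair $(u,x)$ this is an additive problem. The difficulty is that one mixture must serve all pairs, although trajectories with different start vertices merge and then cannot be told apart. We reduce to the following one-dimensional statement.

\begin{lemma}\label{lem:line}
Consider a process with $n^{O(1)}$ vertices whose start vertex $v_0$ is drawn from a given distribution on the first layer. Let $c$ be a reward on the last layer and let $\ell$ assign real labels to the first and last layers, with $|c|,|\ell|\le n^{O(1)}$. Put $\Delta=\ell(Z)-\ell(v_0)$ and let $\delta\ge n^{-O(1)}$. For some $\alpha_1=O(\log^2n)$, we can compute in polynomial time a Markovian policy $\pi$ such that, for every policy $\sigma$,
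\[
\E_\pi[c(Z)+\Delta^2]\ \ge\ \E_\sigma[c(Z)+\Delta^2/\alpha_1]-\delta .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:spread} assuming Lemma~\ref{lem:line}]
We first find labelings $\ell_1,\dots,\ell_J$ of the last layer, where $J=100n^2$, such that for some $\alpha_0=O(\log n)$ and all $y,z$,
\begin{equation}\label{eq:proj}
\max_j\,(\ell_j(z)-\ell_j(y))^2\le\frac{\|\psi(z)-\psi(y)\|^2}{9},
\qquad
\frac1J\sum_j(\ell_j(z)-\ell_j(y))^2\ge\frac{\|\psi(z)-\psi(y)\|^2}{\alpha_0}.
\end{equation}
Let $\ell_j(z)$ be the inner product of $\psi(z)$ with an independent uniform sign vector, divided by $3\sqrt{2\ln(10^4n^4)}$. By Hoeffding's inequality for the first condition and Chebyshev's inequality for the second, \eqref{eq:proj} holds with probability at least $0.9$. We repeat until it does. We may assume $\alpha_0\alpha_1\ge9$.

For $u$ in the first layer and $y$ in the last layer, define the payoff of a Markovian policy $\pi$ against $(u,y)$ as
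\[
\E_{\pi,u}\Bigl[c(Z)+\frac{\|\psi(Z)-\psi(y)\|^2}{9}\Bigr]-\max_\sigma\E_{\sigma,u}\Bigl[c(Z)+\frac{\|\psi(Z)-\psi(y)\|^2}{\alpha_0\alpha_1}\Bigr].
\]
Payoffs are polynomially bounded and can be computed by dynamic programming. Given any distribution over pairs $(u,y)$, we can find a Markovian policy with expected payoff at least $-\delta$. To see this, add a new first layer with a vertex for each pair $(u,y)$. This vertex has a single arc, which leads to $u$, and its $j$th label is $\ell_j(y)$. Apply Lemma~\ref{lem:line} for each $j$, and compare with the policy that plays the maximizing $\sigma$ for its start pair. By~\eqref{eq:proj}, the $J$ resulting policies have expected payoff at least $-\delta$ on average. We take the best one.

With this oracle, the multiplicative weights method for zero-sum games~\cite{FS99} produces in polynomially many rounds a mixture $\K$ with payoff at least $-2\delta$ against every pair.

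Finally, let $x\in\R^n$, and let $y$ be the vertex of the last layer that minimizes $\|\psi(y)-x\|$. For all $z$ we have $\|\psi(y)-x\|\le\|\psi(z)-x\|$ and hence $\|\psi(z)-\psi(y)\|\le2\|\psi(z)-x\|$. Therefore
\[
\tfrac12\|\psi(z)-x\|^2\ \le\ \|\psi(z)-\psi(y)\|^2+\|\psi(y)-x\|^2\ \le\ 9\|\psi(z)-x\|^2 .
\]
The payoff bound for $(u,y)$ now gives the claim with $\alpha=2\alpha_0\alpha_1$, after halving $\delta$.
\end{proof}

In the remainder of this section we prove Lemma~\ref{lem:line}. We write $v_0,\dots,v_m=Z$ for the trajectory and $\F_t$ for the history $(v_0,\dots,v_t)$.

\subsection{The candidate policies}

Let $\sigma$ maximize the right-hand side in Lemma~\ref{lem:line}. It can be computed by solving one additive problem for each start vertex. Let $M$ be a Markovian policy with the same arc probabilities as $\sigma$. We will modify $M$ in $O(\log^2n)$ ways and show that, if none of the modifications is profitable, then $\sigma$ does not move far either.

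\paragraph{Costs.}
Let $c^*(v)$ be the maximum of $\E[c(Z)]$ over all policies started at $v$. An arc $(v,v')$ has \emph{cost} $c^*(v)-c^*(v')\ge0$ if $v$ is a decision vertex, and cost $0$ otherwise. For a policy $\pi$, let $\cost(\pi)$ be the expected total cost and let $D(\pi)=\E_\pi[\Delta^2]$. Then
\[
\E_\pi[c(Z)]=\E[c^*(v_0)]-\cost(\pi),\qquad \cost(M)=\cost(\sigma).
\]
Let $\pi_0$ be a Markovian policy that uses only arcs of cost $0$.

\paragraph{Scales.}
Let $L=O(\log n)$ be a positive multiple of $4$ such that $|\Delta|\le2^{L/4}$ always holds and $2^{-L/2}\le\delta$. The \emph{scales} are the numbers $\lambda=2^j$ for integers $j$ with $|j|\le L/4$. Set
\[
\gamma=10^{-6},\qquad \beta=\gamma^2/64,\qquad a=4L/\beta,\qquad x_i=\frac{i\beta}{2L}\quad(0\le i\le L).
\]
Let $\Theta$ be a set of $O(1)$ points on the unit circle such that every point of the circle is within distance $\beta$ of $\Theta$.

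For a scale $\lambda$, we wrap the labels around the unit circle by setting $\xi(v)=\bigl(\cos\frac{\ell(v)}{\lambda},\sin\frac{\ell(v)}{\lambda}\bigr)$. The \emph{price} of an arc is $a/\lambda^2$ times its cost. For a point $\theta$ on the circle, define
\begin{align*}
\rho_\theta(z)&=\tfrac12\|\xi(z)-\theta\|^2=1-\langle\theta,\xi(z)\rangle,\\
W(v,\theta)&=\max_\pi\ \E_{\pi,v}[\rho_\theta(Z)-\text{total price}],\\
Q(v,\theta)&=\E_{M,v}[\rho_\theta(Z)-\text{total price}],\\
\gap_\theta(v)&=W(v,\theta)-Q(v,\theta)\ \ge\ 0 .
\end{align*}
Thus $W(v,\theta)$ measures how well one can get away from $\theta$ at a low price. It lies in $[0,2]$ because $\pi_0$ is available. Both $\rho_\theta(z)$ and $W(v,\theta)$ are $1$-Lipschitz in $\theta$.

\paragraph{Candidates.}
For each scale $\lambda$, each $\theta\in\Theta$, and each $i<L$, let $\pi_{\lambda,\theta,i}$ maximize $\E[\rho_\theta(Z)-\text{total price}]$ among the policies that act like $M$ at all vertices $v$ with $\gap_\theta(v)\le x_i$. Treating these vertices as chance vertices shows that $\pi_{\lambda,\theta,i}$ can be chosen Markovian and optimal from every vertex. The \emph{candidates} are these policies together with $M$ and $\pi_0$. The algorithm returns the candidate that maximizes $D(\pi)-\cost(\pi)$.

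Let $B$ be this maximum plus $\cost(\sigma)$. The returned policy $\pi$ satisfies $\E_\pi[c(Z)+\Delta^2]=\E_\sigma[c(Z)]+B$, so Lemma~\ref{lem:line} amounts to
\begin{equation}\label{eq:goal}
D(\sigma)\le\alpha_1(B+\delta).
\end{equation}
By the definition of $B$, we have
\begin{equation}\label{eq:B}
\cost(\sigma)\le B,\qquad D(M)\le B,\qquad D(\pi)-\cost(\pi)+\cost(M)\le B\quad\text{for every candidate }\pi .
\end{equation}

\subsection{Analysis of a single scale}

Fix a scale $\lambda$. Let
\[
X=\|\xi(Z)-\xi(v_0)\|\le|\Delta|/\lambda,\qquad \zeta=aB/\lambda^2 .
\]
By~\eqref{eq:B}, the expected total price is at most $\zeta$ under both $\sigma$ and $M$. We first show that $M$ rarely meets a vertex with a large gap. The threshold $x_i$ is needed because a modification of $M$ also redirects, at a price, trajectories that gain very little from it. We choose the threshold by region growing.

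\begin{lemma}\label{lem:gap}
For every $\theta\in\Theta$ we have $\Pr_M[\max_t\gap_\theta(v_t)>\beta]\le8\zeta/\beta+2^{-L}$.
\end{lemma}
\begin{proof}
We suppress $\theta$ and write $q(x)=\Pr_M[\max_t\gap(v_t)>x]$. If $q(x_i)>2q(x_{i+1})$ for all $i<L$, then $q(\beta)\le2^{-L}$. Otherwise, fix $i<L$ with $q(x_i)\le2q(x_{i+1})$. Let $\pi=\pi_{\lambda,\theta,i}$, let $Q'(v)=\E_{\pi,v}[\rho(Z)-\text{total price}]$, and let $\Gamma=\E[Q'(v_0)-Q(v_0)]$.

Since $M$ is among the policies over which $\pi$ is optimal, $Q'(v_t)-Q(v_t)$ is a non-negative supermartingale under $M$. Moreover, $Q'\ge W-x_i$ by backward induction. Indeed, at a vertex with gap at most $x_i$ we have $Q'\ge Q\ge W-x_i$, and at every other vertex $Q'$ and $W$ satisfy the same Bellman recursion. Hence $Q'-Q\ge\gap-x_i$. Stopping when the gap first exceeds $x>x_i$ gives $\Gamma\ge(x-x_i)q(x)$. For $x=\beta$ and $x=x_{i+1}$ we obtain
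\begin{equation}\label{eq:Gamma}
\Gamma\ge\frac\beta2\,q(\beta),\qquad \Gamma\ge\frac{\beta}{2L}\,q(x_{i+1})\ge\frac{q(x_i)}{a}.
\end{equation}

Now couple a trajectory of $M$ and one of $\pi$ so that they coincide until the gap first exceeds $x_i$. Mark the quantities of the latter by a prime. We have $Z'=Z$ outside an event of probability $q(x_i)$, and on that event
\[
\rho(Z')-\rho(Z)\le\|\xi(Z')-\xi(Z)\|\le X+X'\le a(X^2+X'^2)+\frac1{2a}.
\]
Using~\eqref{eq:B} and~\eqref{eq:Gamma}, we conclude that
\[
\Gamma\le\frac a{\lambda^2}\bigl(D(M)+D(\pi)-\cost(\pi)+\cost(M)\bigr)+\frac{q(x_i)}{2a}\le2\zeta+\frac\Gamma2 .
\]
So $\Gamma\le4\zeta$, and the first part of~\eqref{eq:Gamma} finishes the proof.
\end{proof}

Although $M$ and $\sigma$ have the same arc probabilities, they can hit a set with very different probabilities. To pass from $M$ to $\sigma$, we use a quantity that is, up to prices, a supermartingale under \emph{every} policy. The \emph{center} $\theta(v)$ of a vertex $v$ is a point of the circle that minimizes $W(v,\cdot)$. Let $N(v)=W(v,\theta(v))$. In the last layer, $\theta(z)=\xi(z)$. Along the trajectory, put
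\[
\theta_{-1}=\xi(v_0),\qquad \theta_t=\theta(v_t),\qquad R_t=W(v_t,\theta_{t-1})\qquad(0\le t\le m),
\]
and let $\kappa_t$ be the price of the arc $(v_t,v_{t+1})$. The choice of the centers and Bellman's recursion give
\begin{equation}\label{eq:super}
N(v_t)\le R_t,\qquad
\begin{cases}
\E[R_{t+1}\mid\F_t]=N(v_t)&\text{if $v_t$ is a chance vertex,}\\
R_{t+1}\le N(v_t)+\kappa_t&\text{if $v_t$ is a decision vertex.}
\end{cases}
\end{equation}

\begin{lemma}\label{lem:RM}
$\Pr_M[\max_tR_t>\gamma]=O(\zeta+2^{-L})$.
\end{lemma}
\begin{proof}
Suppose that $W(v_t,\xi(v_0))\le4\beta$ for all $t$. Then also $W(v_t,\theta_t)\le4\beta$. When $\pi_0$ is started at $v_t$, the point $\xi(Z)$ therefore has mean squared distance at most $8\beta$ from both $\xi(v_0)$ and $\theta_t$. Hence $\|\theta_t-\xi(v_0)\|\le2\sqrt{8\beta}$ for all $t$. By the Lipschitz property, $R_t\le4\beta+2\sqrt{8\beta}\le\gamma$ for all $t$.

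Thus $\max_tR_t>\gamma$ implies $W(v_t,\xi(v_0))>4\beta$ for some $t$. Let $\theta\in\Theta$ be within distance $\beta$ of $\xi(v_0)$, and consider the martingale $Y_t=\E_M[X^2/2\mid\F_t]$. We have $W(v_t,\theta)>3\beta$ and $Q(v_t,\theta)\le Y_t+\beta$. So $Y_t>\beta$ or $\gap_\theta(v_t)>\beta$. By Doob's maximal inequality and~\eqref{eq:B},
\[
\Pr_M[\max_tY_t>\beta]\le\frac{D(M)}{2\beta\lambda^2}=O(\zeta).
\]
Lemma~\ref{lem:gap} and a union bound over $\Theta$ cover the other case.
\end{proof}

\begin{lemma}\label{lem:transfer}
$\gamma\,\Pr_\sigma[\max_tR_t>2\gamma]\le2\,\Pr_M[\max_tR_t>\gamma]+2\zeta$.
\end{lemma}
\begin{proof}
Split a number $x\ge0$ into $x^\downarrow=\min\{x,\gamma\}$ and $x^\uparrow=x-x^\downarrow$. For a chance vertex $v$, let
\[
e(v)=\sum_{v'}p_v(v')\,W(v',\theta(v))^\uparrow-N(v)^\uparrow=N(v)^\downarrow-\sum_{v'}p_v(v')\,W(v',\theta(v))^\downarrow .
\]
The two expressions agree by~\eqref{eq:super}, and $e(v)\ge0$ by Jensen's inequality. For a decision vertex, let $e(v)=0$. Under every policy, \eqref{eq:super} implies
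\begin{align}
\E[R_{t+1}^\uparrow-R_t^\uparrow-\kappa_t\mid\F_t]&\le e(v_t),\label{eq:e1}\\
e(v_t)&\le\E[R_{t+1}^\uparrow\mid\F_t],\label{eq:e2}\\
e(v_t)&\le\E[R_t^\downarrow-R_{t+1}^\downarrow+\kappa_t\mid\F_t].\label{eq:e3}
\end{align}
The number $\bar e=\E[R_0^\uparrow+\sum_{t<m}e(v_t)]$ depends only on the vertex probabilities. It is therefore the same under $\sigma$ and $M$.

Under $\sigma$, we sum~\eqref{eq:e1} until $R_t$ first exceeds $2\gamma$. Since $e$ and the prices are non-negative, this gives $\gamma\,\Pr_\sigma[\max_tR_t>2\gamma]\le\bar e+\zeta$.

Under $M$, let $\tau$ be the first time with $R_\tau>\gamma$, or $\infty$ if there is none. We have $R_t^\uparrow=0$ for $t<\tau$. By~\eqref{eq:e2}, the term $R_0^\uparrow$ and the terms with $t<\tau$ thus contribute at most $\E[R_\tau^\uparrow\mathbf 1_{\tau<\infty}]$ to $\bar e$. By telescoping~\eqref{eq:e3}, the terms with $t\ge\tau$ contribute at most $\E[R_\tau^\downarrow\mathbf 1_{\tau<\infty}]+\zeta$. As $R_\tau\le2$, we get $\bar e\le2\,\Pr_M[\tau<\infty]+\zeta$.
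\end{proof}

When $R_t$ is small, every cheap continuation ends close to the current center. A trajectory whose center has moved a moderate distance is then very likely to end at a moderate distance. The next lemma makes this precise.

\begin{lemma}\label{lem:goodlambda}
$\Pr_\sigma[X>\frac25]\le\frac1{300}\Pr_\sigma[X\ge\frac15]+O(\zeta+2^{-L})$.
\end{lemma}
\begin{proof}
All probabilities refer to $\sigma$. Let $\tau\ge0$ be the first time with $\|\theta_\tau-\xi(v_0)\|\ge\frac3{10}$. Let $\mathcal E$ be the event that $\tau$ exists and $R_\tau\le2\gamma$. This event is determined at time $\tau$. On $\mathcal E$, both $\theta=\theta_{\tau-1}$ and $\theta=\theta_\tau$ satisfy $W(v_\tau,\theta)\le2\gamma$, so both satisfy
\[
\E[\rho_\theta(Z)\mathbf 1_{\mathcal E}]\le2\gamma\Pr[\mathcal E]+\zeta .
\]
If $\rho_\theta(Z)\le\frac1{200}$ for both, then $\xi(Z)$ is within distance $\frac1{10}$ of both points, and hence $X\in[\frac15,\frac25]$. By Markov's inequality,
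\[
\Pr\bigl[\mathcal E\text{ and }X\notin[\tfrac15,\tfrac25]\bigr]\le800\gamma\Pr[\mathcal E]+400\zeta .
\]
In particular, $\Pr[\mathcal E]\le2\Pr[X\ge\frac15]+800\zeta$. If $X>\frac25$, then $\tau$ exists because $\theta_m=\xi(Z)$. Therefore
\[
\Pr[X>\tfrac25]\le\Pr[\max_tR_t>2\gamma]+1600\gamma\Pr[X\ge\tfrac15]+O(\zeta).
\]
The claim follows from $1600\gamma\le\frac1{300}$ and Lemmas~\ref{lem:RM} and~\ref{lem:transfer}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:line}]
At scale $\lambda$, the event $\lambda\le|\Delta|<2\lambda$ implies $X\ge2\sin\frac12>\frac25$, and $X\ge\frac15$ implies $|\Delta|\ge\lambda/5$. Summing Lemma~\ref{lem:goodlambda} over the $O(L)$ scales gives
\begin{align*}
D(\sigma)&\le2^{-L/2}+\sum_\lambda4\lambda^2\,\Pr_\sigma[\lambda\le|\Delta|<2\lambda]\\
&\le\frac4{300}\,\E_\sigma\Bigl[\sum_{\lambda\le5|\Delta|}\lambda^2\Bigr]+O(LaB)+O(2^{-L/2})
\ \le\ \frac49D(\sigma)+O(L^2B+\delta).
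\end{align*}
This proves~\eqref{eq:goal} with $\alpha_1=O(L^2)$. The hidden constants do not depend on $\sigma$, so $\alpha_1$ can be fixed before $\sigma$ is computed.
\end{proof}

\section{Submodular Markov Decision Processes}\label{sec:mdp}

We now consider a process with layers $V_0=\{s\},V_1,\dots,V_H$, with $n$ vertices, and with a monotone submodular reward $f$ on its vertex set $V$. We identify a trajectory with its set of vertices. By appending dummy vertices we may assume that $H=2^k$ with $k\ge1$. We first treat bounded rewards and remove this assumption in Section~\ref{sec:unbounded}.

\begin{lemma}\label{lem:bounded}
Suppose that $f(\{v\})\le1$ for all $v$ and that $\opt\ge n^{-O(1)}$. Then we can find in polynomial time, with high probability, a deterministic Markovian policy with expected reward at least $\opt/O(\log^4n\log^2H)$.
\end{lemma}

\subsection{The algorithm}

An interval $[i,j]\subseteq[0,H]$ with integer endpoints is \emph{dyadic} if $j-i$ is a power of two that divides $i$. Let $\deg(i)$ be the number of dyadic intervals that start at $i$. For $0<i<H$, the same number of dyadic intervals end at $i$. Also, $k+1$ of them start at $0$, and there are fewer than $2H$ in total.

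\paragraph{The policy.}
For each dyadic interval $[i,j]$ we will compute a mixture $\K_{ij}$ for the process on the layers $V_i,\dots,V_j$. These mixtures are combined as follows. Start with $t_0=0$. While $t_r<H$, choose a uniformly random dyadic interval $[t_r,t_{r+1}]$ that starts at $t_r$, and draw an independent policy from $\K_{t_rt_{r+1}}$ for the decision vertices in the layers $t_r,\dots,t_{r+1}-1$. All of this is done before the process starts, and every outcome is a Markovian policy. We call the resulting mixture $\K$.

\paragraph{The skeleton.}
Under $\K$, the vertices visited at the times $t_0,t_1,\dots$ form a Markov chain, since the draws for different intervals are independent. Its transition probabilities are
\[
T(u,z)=\frac1{\deg(i)}\,\Pr_{\K_{ij},u}[Z=z]\qquad\text{for $u\in V_i$, $z\in V_j$, and $[i,j]$ dyadic.}
\]
Let $S_v$ be the random set of vertices that this chain visits when started at $v$, including $v$. Define
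\[
\nu_v(z)=\Pr[z\in S_v],\qquad w^*_z=\E\bigl[f(\{z\}\mid S_z\setminus\{z\})\bigr]\in[0,1],\qquad F=\E[f(S_s)].
\]
The expected reward of $\K$ is at least $F$. Adding the vertices of $S_s$ from last to first and using the Markov property, we get
\begin{equation}\label{eq:F}
F=\sum_z\nu_s(z)\,w^*_z .
\end{equation}
Let $\delta=n^{-O(1)}$ be sufficiently small. By sampling, the algorithm computes estimates $w_z\le1$ with $w_z^*\le w_z\le w_z^*+\delta$. All estimates are correct with high probability, and we assume this from now on.

\paragraph{Potential and positions.}
Let $\eta=1/(6n^2)$ and $\Lambda=1+2\ln(1+1/\eta)=O(\log n)$. The entropy-like function
\[
\Phi(x)=\Lambda x-(x+\eta)\ln(1+x/\eta)
\]
is concave on $[0,1]$, with $\Phi(0)=0$, $\Phi(1)\ge1$, and $0\le\Phi(x)\le\Lambda x$. We give each vertex $v$ a potential and a position,
\begin{equation}\label{eq:features}
\varphi(v)=\sum_zw_z\,\Phi(\nu_v(z)),\qquad
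\psi(v)=\Bigl(\sqrt{w_z}\,\bigl(\sqrt{\nu_v(z)+\eta}-\sqrt\eta\,\bigr)\Bigr)_{z\in V}.
\end{equation}
Both are polynomially bounded. For $v\in V_j$ they depend only on the mixtures of intervals that start at $j$ or later. We can therefore compute everything in one backward pass, as in Algorithm~\ref{alg:main}.

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{Memoryless policy for bounded rewards}\label{alg:main}
\KwIn{Process with layers $V_0,\dots,V_H$, where $H=2^k$, and a reward $f$ as in Lemma~\ref{lem:bounded}.}
\KwOut{A mixture of Markovian policies.}
\For{$i=H,H-1,\dots,0$}{
  \ForEach{dyadic interval $[i,j]$}{
    Compute $\K_{ij}$ by Lemma~\ref{lem:spread} on the layers $V_i,\dots,V_j$, with rewards $\varphi$ and positions $\psi$.\;
  }
  \ForEach{$u\in V_i$}{
    Compute $T(u,\cdot)$ and $\nu_u$, estimate $w_u$, and compute $\varphi(u)$ and $\psi(u)$ by~\eqref{eq:features}.\;
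  }
}
\Return the mixture $\K$ defined by the $\K_{ij}$.
\end{algorithm}

The \emph{energy} of a trajectory $o=(o_0,\dots,o_H)$ is
\[
\mathrm{En}(o)=\sum_{[i,j]\text{ dyadic}}\|\psi(o_j)-\psi(o_i)\|^2 .
\]
We first show that no policy has an expected energy much larger than $F$.

\begin{lemma}\label{lem:energy}
For the random trajectory $o$ of any policy, $\E[\mathrm{En}(o)]\le\alpha\bigl((k+1)\Lambda(F+n\delta)+2H\delta\bigr)$.
\end{lemma}
\begin{proof}
For $x,y\in[0,1]$, write $\bar x=x+\eta$ and $\bar y=y+\eta$. Applying $\ln t\le t-1$ to $t=\sqrt{\bar y/\bar x}$ gives
\begin{equation}\label{eq:bregman}
\Phi(y)+\Phi'(y)(x-y)-\Phi(x)=\bar x\ln\frac{\bar x}{\bar y}-\bar x+\bar y\ \ge\ \bigl(\sqrt{\bar x}-\sqrt{\bar y}\,\bigr)^2 .
\end{equation}
Let $u\in V_i$ with $i<H$, and draw $Z$ from $T(u,\cdot)$. For $z\ne u$ we have $\nu_u(z)=\E[\nu_Z(z)]$, so~\eqref{eq:bregman} yields
\[
\Phi(\nu_u(z))\ge\E\Bigl[\Phi(\nu_Z(z))+\bigl(\sqrt{\nu_Z(z)+\eta}-\sqrt{\nu_u(z)+\eta}\,\bigr)^2\Bigr].
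\]
This also holds for $z=u$, because $\nu_u(u)=1$, $\nu_Z(u)=0$, and $\Phi(1)\ge1$. We sum these inequalities with the weights $w_z$ and then apply Lemma~\ref{lem:spread} with $x=\psi(u)$. If $\Pr[o_i=u]>0$, this gives
\begin{align*}
\deg(i)\,\varphi(u)&\ge\sum_{j:\,[i,j]\text{ dyadic}}\E_{\K_{ij},u}\bigl[\varphi(Z)+\|\psi(Z)-\psi(u)\|^2\bigr]\\
&\ge\sum_{j:\,[i,j]\text{ dyadic}}\Bigl(\E\Bigl[\varphi(o_j)+\frac1\alpha\|\psi(o_j)-\psi(o_i)\|^2\Bigm|o_i=u\Bigr]-\delta\Bigr).
\end{align*}
Take the expectation over $o_i$ and sum over $i<H$. For $0<i<H$, the term $\E[\varphi(o_i)]$ occurs equally often on both sides and cancels. Since $\varphi\ge0$, we are left with $(k+1)\varphi(s)\ge\E[\mathrm{En}(o)]/\alpha-2H\delta$. Finally, $\varphi(s)\le\Lambda\sum_zw_z\nu_s(z)\le\Lambda(F+n\delta)$ by~\eqref{eq:F}.
\end{proof}

\subsection{Bounding the reward by the energy}

Next we show that a valuable trajectory has large energy. The idea is to start a copy of the skeleton chain at each of its vertices, and to couple the copies so that they overlap as much as possible. For $q\in[0,1]$, let $S_v^q$ be the random set that equals $S_v$ with probability $q$ and is empty otherwise. We write $x_+=\max\{x,0\}$.

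\begin{lemma}\label{lem:coupling}
Let $u,v\in V$ and $q,q'\in[0,1]$, and let $g$ be monotone submodular with $g(\emptyset)=0$. There is a coupling of $S_u^q$ and $S_v^{q'}$ such that
\[
\E\bigl[g(S_u^q\mid S_v^{q'})\bigr]\le\sum_z\bigl(q\nu_u(z)-q'\nu_v(z)\bigr)_+\;\E\bigl[g(\{z\}\mid S_z\setminus\{z\})\bigr].
\]
\end{lemma}
\begin{proof}
We follow the standard construction of a maximal coupling. Start one chain at $u$ with probability $q$ and another at $v$ with probability $q'$. We define randomized stopping rules for them, going through the vertices in topological order. Let $y(z)$ and $y'(z)$ be the probabilities that the respective chain arrives at $z$ without having stopped earlier, and let $\mu(z)=\min\{y(z),y'(z)\}$. On such an arrival, the first chain stops with probability $\mu(z)/y(z)$ and the second with probability $\mu(z)/y'(z)$. As row vectors,
\[
y=q\mathbf 1_u+(y-\mu)T,\qquad y'=q'\mathbf 1_v+(y'-\mu)T .
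\]
Subtracting gives $y-y'=(q\mathbf 1_u-q'\mathbf 1_v)(I-T)^{-1}=q\nu_u-q'\nu_v$. So the first chain \emph{passes} $z$, meaning that it arrives there and does not stop, with probability $y(z)-\mu(z)=(q\nu_u(z)-q'\nu_v(z))_+$.

Both chains stop at $z$ with probability $\mu(z)$. We can thus couple them so that they stop at the same vertex or neither stops. If they stop at $z$, we extend both by the same fresh copy $C$ of $S_z$. Otherwise we let $C=\emptyset$. By the Markov property, the resulting sets are distributed as $S_u^q$ and $S_v^{q'}$.

Both sets contain $C$, so $g(S_u^q\mid S_v^{q'})\le g(S_u^q\mid C)$. The latter is the sum, over the vertices $z$ that the first chain passes, of the marginal value of $z$ with respect to the part of $S_u^q$ after $z$. Conditioned on passing $z$, that part is distributed as $S_z\setminus\{z\}$.
\end{proof}

\begin{lemma}\label{lem:chaining}
Every trajectory $o=(o_0,\dots,o_H)$ satisfies $f(o)\le5\bigl(F+(k+1)\,\mathrm{En}(o)\bigr)$.
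\end{lemma}
\begin{proof}
The truncation $g(S)=\min\{f(S),f(o)\}$ is monotone submodular, and its marginal values are at most those of $f$. Hence $\E[g(\{z\}\mid S_z\setminus\{z\})]\le\min\{w_z,f(o)\}$.

For $1\le t\le H$, let $t^-$ arise from $t$ by turning the lowest one in its binary expansion into a zero. The intervals $[t^-,t]$ are dyadic and distinct. They form a tree on $\{0,\dots,H\}$ with root $0$ and depth at most $k$. Let $\eps=1/(k+1)$ and $q_t=(1-\eps)^{\mathrm{depth}(t)}\ge1/e$. Going down the tree, we sample sets $C_t$ distributed as $S_{o_t}^{q_t}$, so that each pair $(C_t,C_{t^-})$ is coupled as in Lemma~\ref{lem:coupling}.

For $x,y\in[0,1]$, again with $\bar x=x+\eta$ and $\bar y=y+\eta$, we have
\[
x-y\le2\sqrt{\bar x}\,\bigl(\sqrt{\bar x}-\sqrt{\bar y}\,\bigr)\le\eps\bar x+\frac1\eps\bigl(\sqrt{\bar x}-\sqrt{\bar y}\,\bigr)^2 .
\]
Consequently, $((1-\eps)x-y)_+\le\eta+(\sqrt{\bar x}-\sqrt{\bar y})^2/\eps$. Since $q_t=(1-\eps)q_{t^-}$ and $q_{t^-}\le1$, Lemma~\ref{lem:coupling} gives
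\[
\E[g(C_t\mid C_{t^-})]\le n\eta f(o)+(k+1)\|\psi(o_t)-\psi(o_{t^-})\|^2 .
\]
Let $C=\bigcup_tC_t$. Submodularity gives $g(C)\le g(C_0)+\sum_{t\ge1}g(C_t\mid C_{t^-})$. As $C_0$ is distributed as $S_s$ and $Hn\eta\le1/6$, we obtain
\[
\E[g(C)]\le F+f(o)/6+(k+1)\,\mathrm{En}(o).
\]
On the other hand, $g(C)\ge\sum_{t:\,o_t\in C}g(\{o_t\}\mid\{o_0,\dots,o_{t-1}\})$, and each $o_t$ lies in $C$ with probability at least $1/e$. Hence $\E[g(C)]\ge g(o)/e=f(o)/e$. The lemma follows from $1/e-1/6\ge1/5$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bounded}]
Lemmas~\ref{lem:energy} and~\ref{lem:chaining}, applied to an optimal policy, give
\[
\opt\le O(\alpha\Lambda k^2)\,(F+n\delta)=O(\log^4n\log^2H)\,(F+n\delta).
\]
Since $\opt\ge n^{-O(1)}$, we can choose $\delta=n^{-O(1)}$ so that the part involving $\delta$ is at most $\opt/2$. Then $F\ge\opt/O(\log^4n\log^2H)$.

We may view $\K$ as a distribution over deterministic Markovian policies. Their expected rewards lie in $[0,n]$ and have mean at least $F\ge n^{-O(1)}$. Among polynomially many samples, with high probability one has expected reward at least $F/2$. By simulating each sample polynomially often, we find one with expected reward at least $F/4$.
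\end{proof}

\subsection{Arbitrary rewards}\label{sec:unbounded}

In general, the optimum may come from huge rewards that are reached with exponentially small probabilities. We reweight the process so that these events become likely and their rewards become small.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $f(\{v\})\le n^{O(1)}\opt$ for all $v$, we scale $f$ and apply Lemma~\ref{lem:bounded}. For the general case, let $h(v)$ be the maximum expected sum of the singleton values $f(\{u\})$ along a trajectory started at $v$, including $v$. This is an additive problem. We have $\opt\le h(s)\le n\,\opt$, so we may assume $h(s)>0$ and scale $f$ so that $h(s)=1$.

Under every policy, $h(v_t)$ is a non-negative supermartingale along the trajectory $P=(v_0,\dots,v_H)$. Hence $\Pr[v\in P]\,h(v)\le1$ for every $v$. Let
\[
U=\{v: f(\{v\})>h(v)/(2n^2)\}.
\]
Then $\E[f(P\setminus U)]\le1/(2n)\le\opt/2$ under every policy. For each integer power $a$ of two, let $U_a=\{v\in U:a/2<h(v)\le a\}$. These sets partition $U$, and every $v\in U_a$ satisfies $a/(4n^2)<f(\{v\})\le a$. We claim that every trajectory satisfies
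\begin{equation}\label{eq:classes}
f(P\cap U)\le\sum_af(P\cap U_a)\le O(\log n)\,f(P).
\end{equation}
The first inequality is subadditivity. For the second, let $a^*$ be the largest $a$ for which $P$ meets $U_a$. The classes with $a\le a^*/n^3$ contribute at most $a^*/n^2\le4f(P)$ in total. Each of the $O(\log n)$ other classes contributes at most $f(P)$.

\paragraph{The reweighted process.}
Let $h(v)>0$. If $v$ is a chance vertex, the new process moves to $v'$ with probability $p_v(v')h(v')/h(v)$. If $v$ is a decision vertex and the policy chooses $v'$, the move succeeds with probability $h(v')/h(v)\le1$. In both cases the process is killed with the remaining probability, which is non-negative by Bellman's recursion. Vertices with $h(v)=0$ are never reached. To express this in our model, we subdivide every arc by a chance vertex and add a path of dummy vertices for killed trajectories. The new process has horizon $2H$, between $n$ and $O(n^2)$ vertices, and the same decision vertices. We identify the policies of the two processes. The new reward is the monotone submodular function
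\[
f'(S)=\sum_a\frac{f(S\cap U_a)}{a},
\]
whose singleton values are at most $1$.

Fix a policy, and write $\E'$ for expectation in the new process. By telescoping, the probability of a prefix $(v_0,\dots,v_t)$ in the new process is $h(v_t)$ times its original probability. Expand $f(P\cap U_a)$ into marginal values in the order of visit. The marginal value at time $t$ depends only on the prefix up to $t$ and vanishes unless $v_t\in U_a$. Therefore $\E'[f(P\cap U_a)]$ lies between $a/2$ and $a$ times $\E[f(P\cap U_a)]$. Together with~\eqref{eq:classes}, this gives
\[
\tfrac12\,\E[f(P\cap U)]\ \le\ \E'[f'(P)]\ \le\ O(\log n)\,\E[f(P)].
\]
By the left inequality, the new optimum is at least $\opt/4\ge1/(4n)$, so Lemma~\ref{lem:bounded} applies. By the right inequality, the policy that it returns loses only one more factor $O(\log n)$ in the original process.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:universal}]
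Let $\varrho\ge1$ be the ratio in Theorem~\ref{thm:main}. The monotone submodular functions with $f(\emptyset)=0$ and $f(V)\le1$ form a polytope, and $\varrho\,\E_\K[f]-\E_\sigma[f]$ is bilinear in $\K$ and $f$. By Theorem~\ref{thm:main}, for each $f$ some $\K$ makes this expression non-negative. By the minimax theorem, a single $\K$ does so for all $f$ in the polytope. Scaling $f$ and adding a non-negative constant preserve the inequality.
\end{proof}

\section{Policies with Bounded Memory}\label{sec:memory}

In the graph model, a $b$-bit policy may rewrite its register at every vertex that it visits. The new content, and the successor at a decision vertex, are chosen by a randomized rule that depends on the vertex and the old content.

\subsection{The lower bound}

Fix an integer $r\ge1$ and let $m=\max\{1,br^5\}$. The colors are the $(2m)^r$ words of length $r$ over the alphabet $\{1,\dots,m\}\times\{0,1\}$. For $0\le j\le r$ and a word $x$ of length $r-j$, we define a gadget $G_j(x)$.

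The gadget $G_0(x)$ is a single vertex of color $x$. For $j\ge1$, the gadget $G_j(x)$ consists of $2m$ \emph{forks} in series. For $1\le i\le m$, each of the forks $i$ and $m+i$ starts with a branching vertex that has two arcs. Arc $c\in\{0,1\}$ leads into a new copy of $G_{j-1}(x\,(i,c))$, where $x\,(i,c)$ is the word $x$ followed by the letter $(i,c)$. The final vertices of both copies lead to the next fork, if there is one. The first $m$ branching vertices are chance vertices that flip fair coins, and the last $m$ are decision vertices.

The instance is $G_r$ of the empty word, and $f$ counts the distinct colors visited. It is layered and has at most $(6m)^r$ vertices. An agent with full memory collects every color: in each fork $m+i$, it takes the arc opposite to the one that chance took in fork $i$.

\begin{lemma}\label{lem:lower}
On this instance, every $b$-bit policy collects in expectation at most a $21/r$ fraction of the colors.
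\end{lemma}
\begin{proof}
By fixing the randomness of the policy, we may assume that it is deterministic. We flip the coins of all chance vertices in advance.

\paragraph{A stronger agent.}
Let $J$ be a copy of a gadget $G_j(x)$ with $j\ge1$, and let $y\in\{0,1\}^b$. Suppose that the policy is started at fork $m+1$ of $J$ with register content $y$. Let $c^{J,y}\in\{0,1\}^m$ list the arcs that it then chooses in the forks $m+1,\dots,2m$ of $J$. The entry $c_i^{J,y}$ depends only on the coins inside the forks $m+1,\dots,m+i-1$ of $J$. We consider an agent that sees all coins, picks an arbitrary $y_J$ for every copy $J$, and uses the arcs $c^{J,y_J}$ in $J$. The actual run of the policy is one of its options.

Let $\mathcal J$ be a set of $N$ copies of the same gadget $G_j(x)$. Let $X(\mathcal J)$ be the largest fraction of the colors with prefix $x$ that this agent can collect by traversing all copies in $\mathcal J$. It depends only on the coins inside these copies. With $\theta_j=10/(j+10)$, we prove by induction on $j$ that
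\begin{equation}\label{eq:lb}
\E[X(\mathcal J)]\le2\bigl(1-e^{-\theta_jN}\bigr)+j/r^2 .
\end{equation}
For $j=r$ and $N=1$ this gives the bound $2\theta_r+1/r\le21/r$.

\paragraph{The induction.}
The case $N=0$ is trivial. If $\theta_jN\ge1$, the right-hand side of~\eqref{eq:lb} exceeds $1$. This covers $j=0$ and $N>r$, so assume $j\ge1$ and $1\le N\le r$.

Fix one of the $2^{bN}$ vectors $\mathbf y=(y_J)_{J\in\mathcal J}$. Let $\mathcal J_{i,c}$ be the set of copies of $G_{j-1}(x\,(i,c))$ that the agent enters, and let $Y_i^{\mathbf y}=\frac12\bigl(X(\mathcal J_{i,0})+X(\mathcal J_{i,1})\bigr)\in[0,1]$. Different letters $(i,c)$ involve disjoint copies and disjoint colors, so
\[
X(\mathcal J)=\max_{\mathbf y}\frac1m\sum_{i=1}^mY_i^{\mathbf y}.
\]
Reveal the coins in $m$ steps. Step $i$ reveals all coins in the forks $i$ and $m+i$ of all $J\in\mathcal J$, including the coins of nested copies. Then $Y_i^{\mathbf y}$ is known after step $i$, and the choices $c_i^{J,y_J}$ are known before it.

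Condition on the first $i-1$ steps. Each size $|\mathcal J_{i,c}|$ is then a constant $N_c$ plus a $\mathrm{Bin}(N,\frac12)$ variable, where $N_0+N_1=N$. With $\theta=\theta_{j-1}\le1$, convexity gives
\[
\frac12\sum_c\E\bigl[e^{-\theta|\mathcal J_{i,c}|}\bigr]\ge e^{-\theta N/2}\Bigl(\frac{1+e^{-\theta}}2\Bigr)^N=\Bigl(e^{-\theta}\cosh\frac\theta2\Bigr)^N\ge e^{-(\theta-\theta^2/10)N}\ge e^{-\theta_jN}.
\]
The coins inside the entered copies are independent of the sets $\mathcal J_{i,c}$. By induction, the conditional expectation of $Y_i^{\mathbf y}$ is therefore at most $2(1-e^{-\theta_jN})+(j-1)/r^2$.

Let $D^{\mathbf y}$ be the average over $i$ of $Y_i^{\mathbf y}$ minus its conditional expectation. By Hoeffding's lemma, $\E[e^{tD^{\mathbf y}}]\le e^{t^2/(8m)}$ for all $t$. The standard bound on the maximum of subgaussian variables gives
\[
\E\bigl[\max_{\mathbf y}D^{\mathbf y}\bigr]\le\sqrt{\frac{bN\ln2}{2m}}\le\frac1{r^2}.
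\]
This proves~\eqref{eq:lb}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $r=\lfloor\log n/\log(6\max\{1,b\log^5n\})\rfloor$. If $r=0$, the claimed bound is a constant and holds trivially. Otherwise $1\le r\le\log n$, so the instance has at most $(6m)^r\le n$ vertices. Lemma~\ref{lem:lower} gives a ratio of at least $r/21=\Omega(\log n/\log(2+b\log n))$.
\end{proof}

\subsection{The matching upper bound}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $d=\lfloor b^{1/3}\rfloor+1$ and $r=\lceil\log H/\log d\rceil\le\lceil\log n\rceil$. For the analysis, append dummy layers so that there are $d^r$ layers after $V_0$. Split the block $\{1,\dots,d^r\}$ recursively into $d$ consecutive blocks of equal size. We assign to each block $I$ a set $K(I)$ of earlier indices. The top block gets the empty set. If $I$ has children $I_1,\dots,I_d$ with last indices $e_1,\dots,e_d$, then $K(I_i)=K(I)\cup\{e_1,\dots,e_{i-1}\}$.

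\paragraph{The policy.}
Let $o$ be the random trajectory of an optimal policy. For $t=1,2,\dots$, draw $v_t$ from the distribution of $o_t$ conditioned on $o_i=v_i$ for all $i\in K(\{t\})$. For $t>1$, the largest element of $K(\{t\})$ is $t-1$. So the successor of a chance vertex has the prescribed distribution, and this rule defines a policy. Since $K(\{t+1\})\subseteq K(\{t\})\cup\{t\}$, it suffices to store the vertices indexed by the current set. This takes at most $(d-1)r\lceil\log n\rceil\le b$ bits.

\paragraph{The guarantee.}
Let $I$ be a block of size $d^j$. Fix the vertices drawn before $I$, and suppose that the event $\mathcal C$ that $o$ agrees with them on $K(I)$ has positive probability. Write $v_I$ and $o_I$ for the sets of vertices with indices in $I$. We claim the following.
\begin{enumerate}[nosep,label=(\alph*)]
\item The draws in $I$ are well defined, and the last one is distributed as the corresponding vertex of $o$ given $\mathcal C$.
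\item Every monotone submodular $g$ with $g(\emptyset)=0$ satisfies $\E[g(v_I)]\ge\E[g(o_I)\mid\mathcal C]/(j+1)$.
\end{enumerate}
Both statements are clear for $j=0$. For $j\ge1$, apply (a) to the children in order. It shows that $(v_{e_1},\dots,v_{e_d})$ is distributed as $(o_{e_1},\dots,o_{e_d})$ given $\mathcal C$, which proves (a) for $I$.

For (b), first draw $v_I$, and then draw $o$ conditioned on $\mathcal C$ and on $o_{e_i}=v_{e_i}$ for all $i$. Let $P_i=v_{I_1}\cup\dots\cup v_{I_{i-1}}$. By (a) for the children $I_i,\dots,I_d$, the distribution of $o$ given $P_i$ is that of the optimal trajectory conditioned on agreeing with $v$ on $K(I_i)$. We can thus apply (b) to $I_i$ and $g(\,\cdot\mid P_i)$, and obtain
\[
\E[g(v_I)]=\sum_{i=1}^d\E[g(v_{I_i}\mid P_i)]\ge\frac1j\sum_{i=1}^d\E[g(o_{I_i}\mid P_i)]\ge\frac1j\,\E[g(o_I\mid v_I)]\ge\frac{\E[g(o_I)]-\E[g(v_I)]}{j}.
\]
Rearranging proves (b).

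For the top block and $g=f(\,\cdot\mid\{s\})$, we get the ratio $r+1\le2+3\log H/\log b$. The second statement of the theorem follows together with Theorem~\ref{thm:lower}.
\end{proof}

\section{Conclusion}

The worst-case loss of memoryless policies lies between $\Omega(\log n)$ and $O(\log^5n\log^2H)$, and we do not know the right exponent. Three of the logarithms in the upper bound arise in Lemma~\ref{lem:spread}, from the projection to a line, the choice of a scale, and region growing. One comes from the entropy potential and one from the reduction to bounded rewards. The factor $\log^2H$ comes from the dyadic intervals. A ratio of $O(\log n)$ without memory would extend the trade-off of Theorem~\ref{thm:upper} to all memory sizes, up to a factor $\log\log n$.

Our ratio depends on $n$, whereas the quasi-polynomial time guarantee of~\cite{RZ26} depends only on $H$. We leave open whether memoryless policies always achieve a ratio polylogarithmic in $H$ alone, and whether the ratio $O(\log H)$ itself can be reached for Submodular MDPs in polynomial time.

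\end{document}
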